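\documentclass{amsart}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zt}{\widehat{\mathbb{Z}}_2}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\nm}{\operatorname{n}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Tori, Klein bottles, and stable diffeomorphisms of 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Davis proved that homotopy equivalent, closed, orientable, smooth 4-manifolds are stably diffeomorphic when $\kappa_2:H_2(\pi;\Z/2)\to L_4(\Z\pi)$ is injective. We study the problem with no hypothesis on the fundamental group $\pi$ and without orientability. The codimension two obstruction of a simple homotopy equivalence is always a sum of tori and Klein bottles whose fiber circle has 2-power order in $\pi$. For other homotopy equivalences the error is determined by the Whitehead torsion. In the oriented case these surfaces span exactly the kernel of the simple 2-adic $\kappa_2$. They cannot be ignored, even for Spin manifolds: there are simple homotopy equivalent, smooth, Spin 4-manifolds with finite fundamental group which are not stably diffeomorphic.
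\end{abstract}

\maketitle

\section{Introduction}

Our 4-manifolds are closed and connected, and \emph{stably} means after connected sum with copies of $S^2\times S^2$. Davis \cite[Theorem 1.4]{D} proved that homotopy equivalent, orientable, smooth 4-manifolds with fundamental group $\pi$ are stably diffeomorphic if the component
$$\kappa_2:H_2(\pi;\Z/2)\to L_4^h(\Z\pi)$$
of the assembly map is injective. Under this hypothesis he also treated stable homeomorphism, Spin bordism, and the Kirby-Siebenmann invariant. The integral Novikov conjecture implies the hypothesis for torsion-free groups, but it already fails for the cyclic group $C_2$. We ask what is true for an arbitrary group.

Kreck's theory settles the matter when the universal cover is not Spin \cite[Theorem 1.3]{D}. When it is Spin, Teichner \cite{T92,T97} found homotopy equivalent, orientable manifolds which are not stably diffeomorphic. Kasprowski, Nicholson and Vesel\'a \cite{KNV} showed that there are none with abelian fundamental group. They also reduced the orientable problem to finding the kernels of $\kappa_2$ and of its lift $\kappa_2^s$ to simple $L$-theory. For finite groups these maps were studied by Taylor-Williams, by Milgram-Oliver, and in \cite{HMTW,HU}; see \cite{HU} for the history. Our results are stated in terms of the following subgroup.

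\begin{definition}
Suppose $g,h\in\pi$ and $hgh^{-1}=g^\eta$, where $\eta=\pm1$. This relation defines a map to $B\pi$ from the torus if $\eta=1$, and from the Klein bottle if $\eta=-1$. Let $[g,h,\eta]\in H_2(\pi;\Z/2)$ be the image of the fundamental class. Let $T(\pi)$ be the span of those $[g,h,\eta]$ for which the order of $g$ is a power of two. Given $w:\pi\to\{\pm1\}$ with class $w_1\in H^1(\pi;\Z/2)$, put
$$T(\pi,w)=\{t\in T(\pi):\langle w_1^2,t\rangle=0\}.$$
\end{definition}

Let $N$ be a 4-manifold with fundamental group $\pi$, orientation character $w$, and Spin universal cover. Its first two normal Stiefel-Whitney classes come from classes $w_1,w_2$ of $\pi$. Its stable type is recorded in a bordism group, which has a filtration subgroup $F_{2,2}$ with surjections
$$F_{2,2}\longrightarrow E^\infty_{2,2}\longleftarrow H_2(\pi;\Z/2);$$
see Section 2. Put $T_N=\{t\in T(\pi):\langle w_2,t\rangle=0\}$ if $N$ is orientable, and $T_N=T(\pi,w)$ otherwise.

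\begin{theorem}\label{main}
Let $f:M\to N$ be a simple homotopy equivalence of 4-manifolds with Spin universal covers and arbitrary fundamental group $\pi$.
\begin{enumerate}
\item For suitable normal 1-smoothings, $[M]-[N]$ lies in $F_{2,2}$, and its image in $E^\infty_{2,2}$ comes from $T(\pi,w)$.
\item If $N$ is orientable and $w_2$ vanishes on $T(\pi)$, then $\ks(M)=\ks(N)$.
\end{enumerate}
Suppose in addition that $T_N$ maps to zero in $E^\infty_{2,2}$.
\begin{enumerate}\setcounter{enumi}{2}
\item If $\ks(M)=\ks(N)$, then $M$ and $N$ are stably homeomorphic.
\item If $M$ and $N$ are smooth and orientable, they are stably diffeomorphic. If they are smooth and non-orientable, $M$ is stably diffeomorphic to $N$ or to $N\#K3$.
\item If $M$ and $N$ are Spin, then with suitable Spin structures they agree in $\Omega_4^{TopSpin}(B\pi)$, and in $\Omega_4^{Spin}(B\pi)$ if they are smooth.
\end{enumerate}
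\end{theorem}

Kreck's example $\mathbb{RP}^4\#K3$ \cite{K84} shows that the alternative in part 4 is needed. In the orientable case the additional hypothesis holds if every $x\in H^2(\pi;\Z/2)$ with $x^2=w_2x$ vanishes on $T_N$, because the differential $d_2$ into $E^2_{2,2}$ is dual to $Sq^2+w_2$ \cite{T92}.

Theorem \ref{main} rests on a result in surgery theory. For a degree one normal map $f:M\to N$, let $k(f)\in H_2(\pi;\Z/2)$ be the image of the Poincar\'e dual of its codimension two Kervaire invariant \cite[Definition 3.5]{D}. For an abelian group $X$ with involution, write $\widehat H^1(X)=\{u:\bar u=-u\}/\{u-\bar u\}$. Let $\partial:\widehat H^1(\Wh(\pi))\to L_4^s(\Z\pi,w)$ be the map in the Rothenberg sequence.

\begin{theorem}\label{alg}
\begin{enumerate}
\item For every finitely presented $\pi$ and every $w$ there is a homomorphism
$$\rho:L_4^s(\Z\pi,w)\to H_2(\pi;\Z/2)/T(\pi,w)$$
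such that $\rho\circ\kappa_2^s$ is the quotient map.
\item Every homotopy equivalence $f$ of 4-manifolds with these data satisfies $k(f)\equiv\rho\partial[\tau(f)]$ modulo $T(\pi,w)$, where $\tau(f)$ is its Whitehead torsion.
\item For every group $\pi$, with $w=1$, the kernel of
$$H_2(\pi;\Z/2)\xrightarrow{\kappa_2^s}L_4^s(\Z\pi)\to L_4^s(\Zt\pi)$$
is exactly $T(\pi)$.
\end{enumerate}
\end{theorem}

By part 2, the proof of Theorem \ref{main} applies to every homotopy equivalence with $\rho\partial[\tau(f)]=0$. For the following groups we get a complete answer.

\begin{corollary}\label{exact}
Suppose that the centralizer of each involution in $\pi$ is a torsion group not containing $C_2\times C_4$. Then $\ker\kappa_2^s=T(\pi)$ for $w=1$. Hence two oriented, smooth 4-manifolds $M$, $N$ with fundamental group $\pi$, Spin universal covers, and the same normal 1-type are stably simple homotopy equivalent if and only if, for some normal 1-smoothings, $[M]-[N]$ is an element of $F_{2,2}$ of signature zero whose image in $E^\infty_{2,2}$ comes from $T_N$.
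\end{corollary}

The examples of \cite{T92,T97} are not Spin. One might therefore hope that part 5 of Theorem \ref{main} needs no additional hypothesis. This is false.

\begin{theorem}\label{spin}
There are smooth, Spin 4-manifolds with finite fundamental group which are simple homotopy equivalent but not stably homeomorphic.
\end{theorem}

Two things are not done here. We do not determine the integral kernel of $\kappa_2^s$ for every group. It can be smaller than $T(\pi)$, as it is for $C_2\times C_4$ \cite[Theorem A]{HU}. We also do not prove that $\rho\partial$ vanishes for torsion-free groups.

Section 2 deduces Theorem \ref{main} from Theorem \ref{alg}. Section 3 constructs a 2-adic logarithm for arbitrary group rings. In Section 4 we define $\rho$ by lifting a quadratic form to a central extension of $\pi$ and taking the logarithm of its discriminant. The combination of logarithms and central extensions comes from Oliver's computation of $SK_1$ for finite $p$-groups \cite{O}, which Milgram and Oliver related to $\kappa_2^s$ (see \cite[Section 3]{HU}). Section 5 proves Theorem \ref{spin}.

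\section{Stable diffeomorphism of 4-manifolds}

We use smooth notation. In the topological case replace $O$ and $Spin$ by $TOP$ and $TopSpin$, and use \cite{FQ} for transversality and normal bundles.

Let $N$ have Spin universal cover. Its normal 1-type $\xi:B\to BO$ is the homotopy pullback of
$$B\pi\xrightarrow{(w_1,w_2)}K(\Z/2,1)\times K(\Z/2,2)\longleftarrow BO.$$
A normal 1-smoothing is a lift of the stable normal bundle to $B$ which induces an isomorphism on fundamental groups. By \cite[Theorem C]{K}, stable diffeomorphism classes of manifolds of this type correspond to the orbits of $\operatorname{Aut}(\xi)$ on $\Omega_4(\xi)$. The James spectral sequence (see \cite{T92} and \cite[Section 2]{D})
$$H_p(\pi;(\Omega_q^{Spin})^w)\Rightarrow\Omega_{p+q}(\xi)$$
is defined and natural for spaces over $B\pi$. Since $\Omega_3^{Spin}=0$, we have $E^\infty_{2,2}=F_{2,2}/F_{0,4}$. The group $F_{0,4}$ is a quotient of $H_0(\pi;\Z^w)$. It is generated by $K3$, or in the topological case by the $E_8$-manifold.

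\begin{theorem}[{\cite[Theorem A(iii)]{KNV}}]\label{knv}
Two oriented, smooth 4-manifolds of normal 1-type $\xi$ are stably simple homotopy equivalent if and only if they have normal 1-smoothings whose difference lies in $F_{2,2}$, has signature zero, and has image in $E^\infty_{2,2}$ coming from $\ker\kappa_2^s\cap\ker w_2$.
\end{theorem}

For oriented manifolds the next lemma is a weak form of \cite[Theorem 3.12]{D}. We give a proof which does not use an orientation.

\begin{lemma}\label{bordism}
Let $f:M\to N$ be a homotopy equivalence. For suitable normal 1-smoothings, $[M]-[N]$ lies in $F_{2,2}$, and its image in $E^\infty_{2,2}$ is a multiple of the image of $k(f)$.
\end{lemma}

\begin{proof}
Choose a connected surface $\Sigma\subset N$ dual to the codimension two Kervaire invariant. Let $U$ be a disk bundle neighborhood and $N_0$ its closed complement. The Kervaire class vanishes on $N_0$, and $N_0$ has no cohomology above degree three. Since $\pi_i(G/O)=0,\Z/2,0$ for $i=1,2,3$, the normal invariant of $f$ is null-homotopic on $N_0$. So $f$ is normally bordant to a normal map $N_0\cup U'\to N_0\cup U$ which is the identity over $N_0$.

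Stiefel-Whitney classes are defined on $BG$. A normal 1-smoothing of $N$ therefore induces compatible $\xi$-structures on the domains of all normal maps and normal bordisms over $N$. On $M$ this structure is a normal 1-smoothing. Now $[M]-[N]=[U'\cup_\partial-U]$, and this class comes from the bordism group of the restriction of $\xi$ to $\Sigma$. Apply naturality of the spectral sequence to $\Sigma\to B\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{alg}]
We have $k(f)\in T(\pi,w)$, so Lemma \ref{bordism} gives part 1. In the orientable case the proof of \cite[Lemma 3.13]{D} shows that
$$\ks(M)-\ks(N)=\langle w_2,k(f)\rangle.$$
This gives part 2. It also shows that $k(f)\in T_N$ in each of parts 3, 4 and 5, so that there $[M]-[N]\in F_{0,4}$.

If $N$ is orientable, the signature is injective on $F_{0,4}$, and so $[M]=[N]$. If not, $F_{0,4}$ has order at most two. It is detected by $\ks$ in the topological case and generated by $K3$ in the smooth case. Kreck's theorem finishes the proof.
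\end{proof}

\section{The logarithm}

For a group $G$ let $\Lambda G=\varprojlim(\Z/2^m)[G]$ and $\Wh(\Lambda G)=K_1(\Lambda G)/\pm G$. Let $C(G)$ be the 2-adic completion of the free abelian group on the conjugacy classes of $G$. It is torsion-free. We have the trace $\tr:M_n(\Lambda G)\to C(G)$ and the endomorphism $\Phi[g]=[g^2]$ of $C(G)$.

We use the standard fact that a trace of $\log u$ is additive in $u$ and invariant under conjugation. We need it for $u\equiv1$ modulo $2$, and for $u\equiv1$ modulo $1-z$ with $z$ a central involution. In the second case the series converges because $(1-z)^2=2(1-z)$.

For finite groups the following map is the integral logarithm of Oliver and Taylor \cite[Chapter 6]{O}. For infinite groups no power of a unit need be close to $1$, so another construction is required. Ours compares the tensor square with the diagonal, an idea familiar from the cyclotomic trace \cite{BHM}.

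\begin{proposition}\label{gamma}
For each $n$ there is a homomorphism $\Gamma:GL_n(\Lambda G)\to C(G)$, natural in $G$, such that $\Gamma(u)=(1-\frac12\Phi)\tr\log u$ whenever $u\equiv1$ modulo $4$.
\end{proposition}

\begin{proof}
Put $A=M_n(\Lambda G)$. Let $W$ be the 2-adic completion of $A\otimes A$, let $x\mapsto x'$ be the automorphism exchanging the factors, and let $W_0$ be its fixed ring. Write $\nm(x)=x+x'$, so that $\nm(W)$ is an ideal of $W_0$. Form the ring $S=W\oplus W\sigma$, with $\sigma^2=1$ and $\sigma x=x'\sigma$. The rules
$$\vartheta(W)=0,\qquad\vartheta((a\otimes b)\sigma)=\tr(ab)$$
define a trace $\vartheta:S\to C(G)$.

Let $\iota$ be the automorphism of $S$ which fixes $W$ and sends $\sigma$ to $-\sigma$. It is the identity modulo $2$, and $\vartheta\iota=-\vartheta$. Hence
$$\ell(U)=-\tfrac12\vartheta\log(U^{-1}\iota(U))$$
is a homomorphism $S^\times\to C(G)$, and $\ell(U)=\vartheta\log U$ for $U\in1+2S$.

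For $x\in W$ put $U_x=1+x(1+\sigma)$. Then $U_xU_y=U_{x*y}$, where
$$x*y=x+y+x\nm(y),\qquad 1+\nm(x*y)=(1+\nm(x))(1+\nm(y)).$$
If $1+\nm(x)$ is a unit, then $U_x$ has inverse $U_y$ with $y=-x(1+\nm(x))^{-1}$. On such units define
$$\delta(1+\nm(x))=\ell(U_x).$$
To see that this is well defined, it suffices to show that $\ell(U_v)=0$ when $\nm(v)=0$. In that case $v(1+\sigma)$ has square zero, so
$$2\ell(U_v)=\ell(U_{2v})=2\vartheta(v\sigma)=\vartheta(\nm(v)\sigma)=0.$$
Thus $\delta$ is a homomorphism. It is invariant under conjugation by $W_0^\times$, because $W_0$ commutes with $\sigma$.

The elements $E_{ij}g$, with $E_{ij}$ a matrix unit and $g\in G$, form a topological basis of $A$. A product of two of them is a basis element or zero. So $b\mapsto b\otimes b$ on this basis extends linearly to a non-unital ring homomorphism $D:A\to W_0$. Order the basis. For $a=\sum a_bb$ we have
$$a\otimes a-D(a)=\nm\Big(\sum_b\tbinom{a_b}{2}\,b\otimes b+\sum_{b<c}a_ba_c\,b\otimes c\Big).$$
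Consequently the homomorphisms $u\mapsto u\otimes u$ and $u\mapsto D^+(u)=1+D(u-1)$ from $A^\times$ to $W_0^\times$ agree modulo $\nm(W)$. Define
$$\Gamma(u)=\delta\big(D^+(u)^{-1}(u\otimes u)\big).$$
This is natural in $G$. It is a homomorphism by the conjugation invariance of $\delta$.

If $u\equiv1$ modulo $4$, then $D^+(u)^{-1}(u\otimes u)=1+4y$ with $y\in W_0$. Take $x=2y$. Then $\log U_x=\frac12\log(1+4y)(1+\sigma)$. Since $a\mapsto\vartheta(a\sigma)$ is a trace on $W_0$,
\begin{align*}
2\Gamma(u)&=\vartheta\big((\log u\otimes1+1\otimes\log u)\sigma\big)-\vartheta\big(D(\log u)\sigma\big)\\
&=2\tr\log u-\Phi\tr\log u.\qedhere
\end{align*}
\end{proof}

\begin{corollary}\label{vanish}
Let $z\in G$ be a central involution. If $u\in1+(1-z)M_n(\Lambda G)$ is trivial in $\Wh(\Lambda G)$, then $\tr\log u=0$.
\end{corollary}

\begin{proof}
After enlarging $n$, we may write $u$ as a product of commutators and a matrix $\diag(\pm g,1,\dots,1)$. Since $C(G)$ is torsion-free, $\Gamma$ kills elements of finite order. It also kills $\diag(g,1,\dots,1)$. Indeed, by naturality it suffices to check this for $G=\Z$, and $C(\Z)$ embeds in $\prod_mC(\Z/m)$. So $\Gamma(u)=0$.

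Now $u^4\equiv1$ modulo $4$, and $\Phi$ kills $(1-z)C(G)$. Hence $0=\Gamma(u^4)=4\tr\log u$.
\end{proof}

\section{Surgery}

Let $*$ denote the conjugate transpose for the involution $g\mapsto w(g)g^{-1}$. A matrix over $\Z\pi$ or $\Zt\pi$ is \emph{simple} if it is invertible and trivial in $K_1/\pm\pi$. An element of $L_4^s$ is represented by a square matrix $\psi$ with $\psi+\psi^*$ simple. The relations are addition of hyperbolic planes, and $\psi\sim u^*\psi u+a-a^*$ for $u$ simple.

For a degree one normal map $f$ of 4-manifolds, the characteristic class formula \cite[Proposition 3.6]{D} gives
\begin{equation}\label{char}
\theta^s(f)=\kappa_2^s(k(f))+\text{a multiple of the $E_8$-form}.
\end{equation}
Davis works in $L^h$. His proof uses the Sullivan-Wall homomorphism, which is defined in $L^s$, and so applies equally there; compare \cite[Section 2]{KNV}.

Fix $x\in H^2(\pi;\Z/2)$, and let $\{1,z\}\to\tilde\pi\to\pi$ be the corresponding central extension. Pull $w$ back to $\tilde\pi$.

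\begin{definition}
A class function $\epsilon:\tilde\pi\to\Z$ is \emph{admissible} if $\epsilon(1)=1$ and
$$\epsilon(zg)=-\epsilon(g),\qquad\epsilon(g^{-1})=w(g)\epsilon(g),\qquad\epsilon(g^2)\equiv\epsilon(g)\pmod2$$
for all $g\in\tilde\pi$.
\end{definition}

Admissible functions pull back along homomorphisms to $\pi$.

\begin{lemma}\label{adm}
If $x+w_1^2$ vanishes on $T(\pi)$, then there is an admissible function.
\end{lemma}

\begin{proof}
We take $\epsilon=\pm1$ on the elements of 2-power order, including $1$, and $\epsilon=0$ elsewhere. The congruence then holds. The signs can be chosen separately on each orbit of conjugation, inversion, and multiplication by $z$. A consistent choice exists provided that, for $g$ of 2-power order, each relation $hgh^{-1}=z^ig^\eta$ has $(-1)^i=1$ if $\eta=1$, and $(-1)^i=w(g)$ if $\eta=-1$.

Here $i$ is the value of $x$ on the corresponding torus or Klein bottle, and so equals the value of $w_1^2$. The class $w_1^2$ is pulled back from the extension $C_4\to C_2$. Evaluating the relator in $C_4$ shows that its value is $0$ on the torus and $w_1(g)$ on the Klein bottle.
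\end{proof}

Let $\epsilon$ be any admissible function, and let $t=\epsilon\circ\tr$. This is a $\Zt$-valued trace on matrices over $\Lambda\tilde\pi$. Since $\tr(m^2)\equiv\Phi\tr(m)$ modulo $2$, it satisfies
\begin{equation}\label{t}
t(m^*)=t(m),\qquad t(m^2)\equiv t(m)\pmod2.
\end{equation}

Let $\mathcal K$ be the kernel of $\Wh(\Lambda\tilde\pi)\to\Wh(\Lambda\pi)$. Elementary matrices and the units $\pm g$ lift, so every element of $\mathcal K$ is represented by a matrix $u=1+(1-z)b$. By Corollary \ref{vanish}, $d(u)=\frac12t(\log u)$ defines a homomorphism on $\mathcal K$. Explicitly,
\begin{equation}\label{d}
d(u)=\sum_{j\ge1}\frac{(-2)^{j-1}}{j}\,t(b^j)\equiv t(b)-t(b^2)-2t(b^4)\pmod4.
\end{equation}
By \eqref{t}, $d$ takes even values.

Given $\psi$ representing an element of $L_4^s(\Zt\pi,w)$, lift it to a matrix $\tilde\psi$ over $\Lambda\tilde\pi$. As $1-z$ lies in the radical, $\tilde\psi+\tilde\psi^*$ is invertible, and its class lies in $\mathcal K$. Put
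$$\rho_\epsilon(\psi)=\tfrac12d(\tilde\psi+\tilde\psi^*)\bmod2.$$

\begin{lemma}\label{rho}
This defines a homomorphism $\rho_\epsilon:L_4^s(\Zt\pi,w)\to\Z/2$, which is natural under pullback of $\epsilon$ and vanishes on the $E_8$-form.
\end{lemma}

\begin{proof}
Put $\nu=(\tilde\psi+\tilde\psi^*)^{-1}$. Replacing $\tilde\psi$ by $\tilde\psi+(1-z)a$ multiplies $\tilde\psi+\tilde\psi^*$ by $1+(1-z)b$, where $b=\nu(a+a^*)$. By \eqref{t},
$$t(b)=2t(\nu a),\qquad t(b^2)=2t((\nu a)^2)+2t(\nu a\nu a^*),\qquad t(b^4)\equiv0\pmod2.$$
Now $\nu=c+c^*$ with $c=\nu\tilde\psi\nu$, and $a\nu a^*$ is hermitian. So $t(\nu a\nu a^*)=2t(ca\nu a^*)$ is even. Also $t((\nu a)^2)\equiv t(\nu a)$ modulo $2$. Thus \eqref{d} vanishes modulo $4$, and $\rho_\epsilon$ does not depend on the lift.

The invariant is additive and natural. It vanishes on unimodular forms with entries in $\Z$, since these are their own lifts. After stabilization a simple matrix $u$ has a simple lift $\tilde u$. Lifting $u^*\psi u+a-a^*$ to $\tilde u^*\tilde\psi\tilde u+\tilde a-\tilde a^*$ shows that the remaining relation is respected.
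\end{proof}

\begin{proposition}\label{value}
For every admissible $\epsilon$ and every $y\in H_2(\pi;\Z/2)$, we have $\rho_\epsilon\kappa_2^s(y)=\langle x,y\rangle$.
\end{proposition}

\begin{proof}
Represent $y$ by a map from a connected surface $\Sigma$, and add three cross-caps on which the map is constant. By naturality we may assume that $y=[\Sigma]$ and
$$\pi=\langle a_1,\dots,a_k\mid r\rangle,\qquad r=a_1^2\cdots a_k^2,\quad k\ge3.$$
Let $F$ be the free group on the $a_i$. Choose lifts of the $a_i$ to get a homomorphism $F\to\tilde\pi$. It sends $r$ to $z^{\langle x,y\rangle}$.

We construct a form over $\Z F$. The matrix $\phi$ below is a version of Turaev's intersection form on the punctured surface \cite{Tu}. Put
$$J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad e=\begin{pmatrix}0&-1\\1&1\end{pmatrix},\qquad S_i=\begin{pmatrix}1&0\\0&-w(a_i)\end{pmatrix}.$$
Give $R=M_2(\Z F)$ the involution $m^\dagger=J^{-1}m^*J$, and extend it to matrices over $R$ by transposition. Then $e+e^\dagger=1$, and $X_i=a_i^{-1}S_i$ satisfies $X_i^\dagger=-X_i^{-1}$. Let $v$ be the column with entries $v_i=1-X_i$. Let $\phi$ be the upper triangular $k\times k$ matrix over $R$ with
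$$\phi_{ii}=X_i,\qquad\phi_{ij}=-v_iv_j^\dagger\quad(i<j).$$
It is simple, and $\phi+\phi^\dagger=-vv^\dagger$. Hence $\mu=\phi+vev^\dagger$ satisfies $\mu^\dagger=-\mu$, and $\lambda=J\mu$ is a hermitian $2k\times2k$ matrix over $\Z F$. The coefficient of $1\in F$ in its $i$th diagonal block is $J(e-S_ieS_i)$, which is even. Since $F$ has no involutions, $\lambda=\psi+\psi^*$ for some $\psi$.

Let $p=\phi^{-1}v$ and $R_i=1+\sum_{j\ge i}v_j^\dagger p_j$, so that $R_{k+1}=1$. The equation $\phi p=v$ reads $p_i=X_i^{-1}v_iR_{i+1}$. Therefore
$$R_i=(1+v_i^\dagger X_i^{-1}v_i)R_{i+1}=X_i^{-2}R_{i+1}=a_i^2R_{i+1},$$
and $v^\dagger p=r-1$. Now $\lambda=J\phi(1+pev^\dagger)$. For rectangular matrices $a$ and $b$, the matrix $1+ab$ is invertible if $1+ba$ is, and then the two agree in $K_1$. Thus, over both $\Z\pi$ and $\Lambda\tilde\pi$, the matrix $\lambda$ is invertible and has the torsion of
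$$1+(r-1)e.$$

Over $\Z\pi$ this is the identity, so $\psi$ defines a class in $L_4^s(\Z\pi,w)$. The same matrix gives a lift to $\Lambda\tilde\pi$. If $\langle x,y\rangle=0$, then $\rho_\epsilon(\psi)=0$. Otherwise we apply \eqref{d} with $b=-e$. Since $t(b)=t(b^2)=t(b^4)=-1$, we get $d\equiv2$ modulo $4$. So
\begin{equation}\label{psi}
\rho_\epsilon(\psi)=\langle x,y\rangle\quad\text{for all $x$ and all admissible $\epsilon$.}
\end{equation}

The group $\pi$ is torsion-free and hyperbolic. Its assembly map is therefore an isomorphism, for every $w$ and every decoration \cite{BL}. As $\Sigma$ is 2-dimensional, $L_4^s(\Z\pi,w)$ is generated by the $E_8$-form and $\kappa_2^s(y)$. Since $T(\pi)=0$, the nonzero class in $H^2(\pi;\Z/2)$ has an admissible function. By \eqref{psi} and Lemma \ref{rho}, $\psi$ is not a multiple of $E_8$. So $\psi\equiv\kappa_2^s(y)$ modulo $E_8$, and \eqref{psi} proves the proposition.
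\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}, parts 1 and 2]
The classes $x$ for which $x+w_1^2$ vanishes on $T(\pi)$ span the annihilator of $T(\pi,w)$. Choose a basis among them, and an admissible function for each basis element. Take the resulting $\rho_\epsilon$ as the coordinates of $\rho$. Proposition \ref{value} gives part 1.

The simple surgery obstruction of a homotopy equivalence $f$ is a hyperbolic form whose basis differs from the standard one by $\pm\tau(f)$. That is, $\theta^s(f)=\partial[\tau(f)]$. Applying $\rho$ to \eqref{char} gives part 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}, part 3]
The kernel lies in $T(\pi)$ by Lemma \ref{adm} and Proposition \ref{value}. Conversely, each generator of $T(\pi)$ comes from a group $G=C\rtimes_\alpha\Z$, with $C$ a cyclic 2-group and $\alpha=\pm1$. We show that the 2-adic $\kappa_2^s$ vanishes for $G$. Put $A=\Zt C$ and $Y=K_1(A)/\pm C$, and let $X$ be the image of $Y$ in $K_1(\Zt G)/\pm G$.

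First we show vanishing in $L_4^X(\Zt G)$. An element in the image of $\kappa_2^s$ is the obstruction of a normal map of closed manifolds over $BG$. Cut it along the preimage of a point under $BG\to S^1$. This gives a 3-dimensional quadratic Poincar\'e complex $D$ over $A$ and a cobordism over $A$ from $D$ to $\alpha_*D$. The ring $A$ is complete and local with residue field $\mathbb F_2$. By \cite{W3}, $L_3^h(A)=0$ and $L_4^h(A)=L_4^h(\Zt)$. Cap the two ends with a null-cobordism of $D$ and its translate by $\alpha$. Over $\Zt G$ the generator of $\Z$ identifies the caps, so they cancel, and all torsions involved lie in $X$. Our element is thus induced from $L_4^h(\Zt)$. The augmentation splits off this group and kills the image of $\kappa_2^s$, so the element is zero.

By the Rothenberg sequence, it remains to show that $\widehat H^1(X)=0$. By \cite[Theorems 6.6 and 7.3]{O} there is an exact sequence, compatible with the involutions,
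$$0\to Y\to\Zt C\to\{\pm1\}\times C\to0,$$
in which $g\in C$ maps to $(-1,g)$. The invariants of the middle term map onto those of the last, and $\widehat H^1(\Zt C)=0$. So $Y$ is torsion-free and $\widehat H^1(Y)=0$.

The formula of Farrell and Hsiang \cite{FH} for $K_1$ of a twisted Laurent ring gives $X=Y/(1-\alpha)Y$. This settles the case $\alpha=1$. If $\alpha=-1$, it acts on $Y$ as the involution, and so $\widehat H^1(X)$ consists of the elements of $X$ killed by $2$. Suppose $2u=v-\bar v$ in $Y$. Then $u+\bar u=0$, as $Y$ is torsion-free. Since $\widehat H^1(Y)=0$, the element $u$ vanishes in $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exact}]
Consider a generator $[g,h,\eta]$ of $T(\pi)$. It is zero if $g=1$. Otherwise $h$ centralizes the involution in $\langle g\rangle$, and so has finite order. Replacing $h$ by an odd power replaces the surface by an odd degree cover and leaves the class unchanged. So we may assume that $E=\langle g,h\rangle$ is a finite 2-group. It does not contain $C_2\times C_4$.

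If $E$ is abelian, it is cyclic or $C_2\times C_2$. If not, $g$ has order at least four, so the abelian subgroup $\langle g,h^2\rangle$ of index two is cyclic. Then $E$ is dihedral, semidihedral, or quaternion. For all these groups $\kappa_2^s=0$ \cite[Theorem A]{HU}. Hence $T(\pi)\subseteq\ker\kappa_2^s$. Now use Theorems \ref{alg} and \ref{knv}.
\end{proof}

\section{A Spin example}

Let $F\cong C_2^7$ have basis $g,f_1,\dots,f_6$. In the free group on $h,s_1,\dots,s_6$, put $r_0=h$ and $r_i=r_{i-1}s_ir_{i-1}s_i^{-1}$. Let
$$Q=\langle h,s_1,\dots,s_6\mid r_6\rangle,\qquad\Pi=F\rtimes Q.$$
Here $h$ acts trivially on $F$, while $s_i$ sends $f_i$ to $f_ig$ and fixes the other basis elements. Thus $g$ is central in $\Pi$.

For $I\subseteq\{1,\dots,6\}$, let $s_I$ be the product of the $s_i$ with $i\in I$, in decreasing order. Then, with the factors in a suitable order,
\begin{equation}\label{rel}
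r_6=\prod_Is_Ihs_I^{-1}.
\end{equation}
The $s_I$ represent the elements of the image $C_2^6$ of $Q$ in $\operatorname{Aut}(F)$. This group acts simply transitively on the set $\mathcal X$ of homomorphisms $F\to C_2$ which are non-trivial on $g$. Fix $\chi_0\in\mathcal X$.

\begin{lemma}\label{dies}
$\kappa_2^s[g,h,1]=0$ in $L_4^s(\Z\Pi)$.
\end{lemma}

\begin{proof}
We use the correspondence of \cite[Chapter 3]{R} between linking forms on modules of odd exponent with length one resolutions, and 3-dimensional quadratic Poincar\'e complexes. Since $2$ is invertible on such modules, hermitian linking forms are uniquely quadratic, and their isometries lift to self-equivalences of the complexes, uniquely up to homotopy.

Put $C=\langle g\rangle$. Give $P_0=\Z C/(2-g)$ the linking form $(a,b)\mapsto\bar ab/(2-g)$, with values in $\mathbb QC/\Z C$. The module $P_0$ is $\Z/3$, with $g$ acting by $-1$. We claim that its complex $D_0$ is nonzero in $L_3(\Z C)$.

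If not, the localization sequence shows that $P_0$ is Witt equivalent to the boundary of a quadratic form over $\Z C$ which is nonsingular modulo $2$. Setting $g=1$ and $g=-1$ gives two integral quadratic forms which agree modulo $2$. Up to sign and odd squares, their determinants are $1$ and $3$. But the Arf invariant vanishes exactly when the determinant is $\pm1$ modulo $8$ \cite{L}. This contradiction proves the claim.

We have $\Wh(C)=0$ and $L_3^s(\Z C)=\Z/2$ \cite[Theorem 13A.1]{W}. The generator is the product of the Kervaire problem $T^2\to S^2$ with a circle representing $g$, since $\kappa_1^s$ is injective \cite[Theorem A]{HU}. Multiplying by a second circle, representing $h$, gives $\kappa_2^s[g,h,1]$. This class is therefore the algebraic mapping torus of $h$ acting on the simple complex $D=D_0\otimes_{\Z C}\Z\Pi$. The linking form of $D$ is the right module $P=\mathbb F_3\Pi/(1+g)$, on which $\Pi$ acts by isometries from the left.

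The idempotents of $\mathbb F_3F$ give an orthogonal decomposition $P=\bigoplus_{\chi\in\mathcal X}P_\chi$. If $q\in Q$ centralizes $F$, let $q_\chi$ be the isometry which is $q$ on $P_\chi$ and the identity on the other summands. Then $sq_\chi s^{-1}=(sqs^{-1})_{s\chi}$ for $s\in Q$. In the abelianization of the isometry group of $P$, equation \eqref{rel} gives
$$[h]=\sum_I[h_{s_I^{-1}\chi_0}]=\sum_I[(s_Ihs_I^{-1})_{\chi_0}]=[(r_6)_{\chi_0}]=0.$$
So $h$ acts on $P$ as a product of commutators $\prod_j[a_j,b_j]$ of isometries. On $P\oplus P\oplus P$ we then have
$$h\oplus1\oplus1=\prod_j\,[a_j\oplus a_j^{-1}\oplus1,\ b_j\oplus1\oplus b_j^{-1}],$$
and the isometries inside these commutators have zero Whitehead torsion.

The mapping torus is a homomorphism from the simple self-equivalences of a simple complex to the abelian group $L_4^s(\Z\Pi)$, since composing equivalences corresponds to stacking mapping cylinders. It is also additive for direct sums. It therefore vanishes on $h\oplus1\oplus1$, and so on $h$.
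\end{proof}

Let $y\in\Omega_3^{Spin}(BF)$ be the product of a circle representing $g$ with the Lie-framed torus, which maps trivially. Let $\beta\in\Omega_4^{Spin}(B\Pi)$ be the product of $y$ with a circle representing $h$. Give both circles the bounding Spin structure. Then $2\beta=0$, and $\beta$ is an element of $F_{2,2}$ of signature zero whose image in $E^\infty_{2,2}$ is that of $[g,h,1]$.

\begin{lemma}\label{survives}
$\beta\ne0$.
\end{lemma}

\begin{proof}
The group $Q$ is the HNN extension of the free group $H=\langle h,s_1,\dots,s_5\rangle$ in which $s_6$ inverts $r_5$. So its presentation complex is aspherical. In the spectral sequence
$$H_p(Q;\Omega_q^{Spin}(BF))\Rightarrow\Omega_{p+q}^{Spin}(B\Pi)$$
no differential meets the column $p=1$. The image of $\beta$ in that column is the class of the cycle $y\otimes h$. By \eqref{rel}, the $h$-coordinate of a cellular boundary has the form $\sum_I(s_I)_*m$ with $m\in\Omega_3^{Spin}(BF)$.

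Recall that $\Omega_3^{Spin}(BC_2)\cong\Omega_2^{Pin^-}\cong\Z/8$ \cite{KT}. Counting orders shows that $H_1(C_2;\Omega_2^{Spin})$ survives in it, so $(\chi_0)_*y\ne0$. It therefore suffices to prove that $\sum_{\chi\in\mathcal X}\chi_*m=0$ for every $m$.

Write homomorphisms to $C_2$ additively, and let $\chi_1,\dots,\chi_6$ be the coordinates dual to $f_1,\dots,f_6$. Put $b(\chi)=\chi_*m$ and $\Delta_ib(\chi)=b(\chi+\chi_i)-b(\chi)$. By the stable splitting of a product of spaces, the map $m\mapsto(\prod_{i\in I}\Delta_i)b(\chi_0)$ factors through
$$\widetilde\Omega_3^{Spin}\big((BC_2)_+\wedge(BC_2)^{\wedge|I|}\big).$$
This group is zero for $|I|\ge4$. Hence in $\Z/8$,
$$\sum_{\chi\in\mathcal X}b(\chi)=\prod_{i=1}^6(2+\Delta_i)\,b(\chi_0)=\sum_{|I|\le3}2^{6-|I|}\prod_{i\in I}\Delta_i\,b(\chi_0)=0.$$
\end{proof}

We now pass to a finite group. Kasprowski and Nicholson \cite{KN} make a similar passage from a virtually free group.

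\begin{lemma}\label{finite}
The image of $\beta$ in $\Omega_4^{Spin}(B\pi)$ is nonzero for some finite quotient $\pi$ of $\Pi$.
\end{lemma}

\begin{proof}
The mod 2 cohomology of a finitely generated virtually free group is the direct limit of that of its finite quotients \cite[I.2.6]{S}. We first show the same for $\Pi$.

The group $\Pi$ is an HNN extension of $F\rtimes H$ along $F\times\langle r_5\rangle$. Let $K$ range over the finite index normal subgroups of $H$ which act trivially on $F$. Let $\Pi_K$ be the corresponding HNN extension of the finite group $F\rtimes(H/K)$. It is virtually free. The groups $K$ are cofinal among the finite index subgroups of $F\rtimes H$. The groups $K\cap\langle r_5\rangle$ are cofinal among those of $F\times\langle r_5\rangle$, since $r_5$ has infinite order in $H_1(H)$. The Mayer-Vietoris sequence gives $H^*(\Pi;\Z/2)=\varinjlim H^*(\Pi_K;\Z/2)$. Every finite quotient of $\Pi$ factors through some $\Pi_K$, and the assertion follows.

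Dually, the homology of $\Pi$ with coefficients in a finite abelian 2-group is the inverse limit of that of its finite quotients. Inverse limits of finite groups are exact. So the Atiyah-Hirzebruch spectral sequence gives
$$\Omega_4^{Spin}(B\Pi;\Z/2^m)\cong\varprojlim_\pi\Omega_4^{Spin}(B\pi;\Z/2^m).$$
As $\Omega_4^{Spin}(B\Pi)$ is finitely generated, the element $\beta$ of order two is nonzero on the left for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spin}]
Take $\pi$ from Lemma \ref{finite}. By surgery below the middle dimension, there are smooth Spin 4-manifolds $M$ and $N$ with fundamental group $\pi$ representing the image of $\beta$ and zero, respectively. By Lemma \ref{dies}, naturality of $\kappa_2^s$, and Theorem \ref{knv}, we may stabilize them so that they are simple homotopy equivalent. Since $\operatorname{Aut}(\xi)$ fixes zero, they are not stably diffeomorphic. By Gompf's theorem \cite{G}, stably homeomorphic, orientable, smooth 4-manifolds are stably diffeomorphic. So $M$ and $N$ are not stably homeomorphic.
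\end{proof}

\end{document}
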